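\documentclass[12pt]{amsart}
\usepackage{a4,amssymb,amsthm,amsmath}

\newcommand{\mg}[1]{#1^{\times}}
\newcommand{\nat}{\mathbb{N}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\ff}{\mathbb{F}}
\newcommand{\Br}{\mathsf{Br}}
\newcommand{\ind}{\mathsf{ind}}
\newcommand{\cd}{\mathsf{cd}}
\newcommand{\I}{\mathsf{I}}
\newcommand{\N}{\mathsf{N}}
\newcommand{\Nrd}{\mathsf{Nrd}}
\newcommand{\End}{\mathsf{End}}
\newcommand{\CH}{\mathsf{CH}}
\newcommand{\tr}{\mathsf{tr}}
\newcommand{\dlog}{\operatorname{dlog}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\TC}{\mathbf{TC}}
\newcommand{\TR}{\mathbf{TR}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem{mainthm}{Theorem}
\newtheorem*{cor*}{Corollary}
\swapnumbers
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
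\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}

\title{Fields with bounded Brauer $p$-torsion index}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $p$ be a prime and $F$ a field over which all central simple algebras of exponent $p$ have index at most $p^n$. If $p$ is odd and $F$ contains a primitive $p$th root of unity, then the mod $p$ Galois cohomology of $F$ vanishes from degree $2n+2$ on. If $F$ has characteristic $p$, then its Kato--Milne cohomology vanishes from degree $n+3$ on. Both bounds are optimal for every $n\geq 1$. The first proof uses zero-cycles on Severi--Brauer varieties, and the second uses the cyclotomic trace.

\medskip\noindent
{\sc Keywords:} central simple algebra, index, cyclic algebra, Milnor $K$-theory, divided powers, Kato--Milne cohomology, cohomological dimension

\medskip\noindent
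{\sc Classification (MSC 2020):} 11E81, 12G05, 16K50, 19D45, 19D55
\end{abstract}

\maketitle

\section{Introduction}

Fix a prime number $p$ and a field $F$. Write $\Br_p(F)$ for the $p$-torsion subgroup of the Brauer group $\Br(F)$. The \emph{Brauer $p$-torsion index of $F$} is
$$\lambda'_p(F)\,=\,\sup\{\log_p(\ind(\alpha))\mid \alpha\in\Br_p(F)\}\,\in\,\nat\cup\{\infty\}\,.$$

We compare this invariant with the following groups $H^m_p(F)$, where $m\geq 1$. If the characteristic of $F$ is not $p$, let $H^m_p(F)=H^m(F,\mu_p^{\otimes (m-1)})$. When $F$ contains a primitive $p$th root of unity, the norm residue theorem identifies this group with the Milnor $K$-group $K_mF$ modulo $p$. If $F$ has characteristic $p$, let $H^m_p(F)$ be the Kato--Milne group, that is, the quotient of $\Omega_F^{m-1}$ by the subgroup generated by the exact forms and the forms
$$(a^p-a)\dlog b_1\wedge\dots\wedge\dlog b_{m-1}\qquad (a\in F,\ b_1,\dots,b_{m-1}\in\mg F)\,.$$
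In both cases $H^2_p(F)=\Br_p(F)$. If $F$ contains a primitive $p$th root of unity or has characteristic $p$, then these groups are generated by symbols, so their vanishing in one degree implies their vanishing in all higher degrees.

For a nonreal field $F$ of characteristic different from $2$ with $\lambda'_2(F)<\infty$, K.J.~Becher \cite[Theorem 1]{Bec23} proved that $\I^{2\lambda'_2(F)+2}F=0$, where $\I F$ is the fundamental ideal of the Witt ring. Equivalently,
$$H_2^{2\lambda'_2(F)+2}(F)=0\,.$$
Earlier, B.~Kahn \cite{Kah00} had used divided powers to obtain vanishing results in terms of the symbol length. That method applies to odd primes as well, but a bound on the symbol length is a stronger hypothesis than the same bound on $\lambda_p'$. Becher's proof rests on quadratic trace forms, and so it is tied to the prime $2$ and to characteristic different from $2$. We determine the optimal bound for odd primes and in characteristic $p$.

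\begin{mainthm}[Theorem \ref{T1}]\label{A}
Suppose that $p$ is odd, that $F$ contains a primitive $p$th root of unity and that $\lambda'_p(F)<\infty$. Then $H_p^{2\lambda'_p(F)+2}(F)=0$.
\end{mainthm}

The degree cannot be lowered. Over $F=\cc(\!(t_1)\!)\ldots(\!(t_{2n+1})\!)$, the mod $p$ cohomology ring is the exterior algebra on $2n+1$ generators. Hence $H_p^{2n+1}(F)\neq 0$, and each element of $\Br_p(F)$ is a sum of $n$ symbols, so that $\lambda_p'(F)=n$. Nor can the root of unity be dispensed with: for odd $p$, the field $\rr(\!(t_1)\!)\ldots(\!(t_m)\!)$ has no $p$-torsion in its Brauer group, while $\{t_1,\dots,t_m\}$ is not divisible by $p$.

If the index is bounded over all finite extensions, then no root of unity is needed, and we obtain a bound on the cohomological dimension.

\begin{cor*}
Suppose that $p$ is odd and that $\lambda'_p(L)\leq n$ for all finite separable extensions $L/F$. Then $\cd_p(F)\leq 2n+1$.
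\end{cor*}
\begin{proof}
In characteristic $p$ one has $\cd_p(F)\leq 1$. Otherwise, let $F'$ be the fixed field of a Sylow $p$-subgroup of the absolute Galois group of $F$. It is a directed union of finite separable extensions of $F$ containing $\mu_p$. Theorem~\ref{A} gives $H^{2n+2}(F',\zz/p)=0$, so $\cd_p(F)=\cd_p(F')\leq 2n+1$.
\end{proof}

In characteristic $p$, the factor $2$ disappears from the bound. Here $p=2$ is allowed.

\begin{mainthm}[Theorem \ref{T2}]\label{B}
Suppose that $F$ has characteristic $p$ and that $\lambda'_p(F)<\infty$. Then $H_p^{\lambda'_p(F)+3}(F)=0$.
\end{mainthm}

If $\lambda'_p(F)=0$, then $H^2_p(F)=0$ by definition. For every other value, Theorem~\ref{B} is optimal: for $n\geq 1$, the field
$$F=\ff_p(\!(t_1)\!)\ldots(\!(t_{n+1})\!)$$
satisfies $\lambda'_p(F)=n$ and $H_p^{n+2}(F)\neq 0$ (Proposition~\ref{P:example}).

\begin{cor*}
If $F$ has characteristic $2$ and $\lambda'_2(F)<\infty$, then every quadratic $(\lambda'_2(F)+3)$-fold Pfister form over $F$ is hyperbolic.
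\end{cor*}
\begin{proof}
Set $m=\lambda_2'(F)+3$. Kato's isomorphism $H_2^m(F)\simeq \I_q^mF/\I_q^{m+1}F$ \cite{Kat82} and Theorem~\ref{B} show that such a form lies in $\I_q^{m+1}F$. Its dimension is less than $2^{m+1}$, so it is hyperbolic by the Hauptsatz \cite[Theorem 23.7]{EKM08}.
\end{proof}

For $p=2$ and $\lambda'_2(F)=1$, Theorem~\ref{B} is due to A.~Chapman and A.~Dolphin \cite[Theorem 4.3]{CD17}. For odd $p$ they obtained $H^4_p(F)=0$ from the isotropy of certain forms of degree $p$. They asked whether it suffices that any two cyclic algebras of degree $p$ be separably linked \cite[Question 4.6, first part]{CD17}, and Theorem~\ref{T2} shows that it does. To our knowledge, both theorems are new whenever $\lambda_p'(F)\geq 2$.

We prove the theorems in a more precise form. From a nonzero cohomology group we obtain a division algebra which is a tensor product of cyclic algebras. Their common degree may be any power $q$ of $p$, provided, in characteristic different from $p$, that $q>2$ and $\mu_q\subseteq F$. Throughout, $q$ denotes a power of $p$ with $q>1$.

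\section{Symbols and divided powers}

In this section and the next, we assume that $q>2$ and that $F$ contains a primitive $q$th root of unity $\zeta$. In particular $-1\in F^{\times p}$. We write $(a,b)_q$ for the symbol algebra of degree $q$ attached to $a,b\in\mg F$ and $\zeta$, and we set $k_mF=K_mF/pK_mF$.

The norm residue theorem \cite{MS82,Voe11} states that $K_mF/p^r\simeq H^m(F,\zz/p^r(m))$ for all $m,r\in\nat$. We use the following consequences.

\begin{enumerate}
\item[(N1)] The algebra $\bigotimes_i(a_i,b_i)_q$ is split if and only if $\sum_i\{a_i,b_i\}\in qK_2F$.
\item[(N2)] If $\zeta\in F^{\times p}$, then every $y\in K_2F$ with $qy=0$ lies in $pK_2F$.
\item[(N3)] The map $H^{m+1}(F,\zz/p(m))\to H^{m+1}(F,\qq_p/\zz_p(m))$ is injective.
\item[(N4)] For $c\in\mg F$ and $m\geq 1$, the kernel of $k_mF\to k_mF(\sqrt[p]{c})$ is $\{c\}\cdot k_{m-1}F$.
\end{enumerate}
For (N2), note that multiplication by $q$ from $K_2F/p$ to $K_2F/pq$ corresponds to the inclusion of the $p$-torsion into the $pq$-torsion of $\Br(F)$. Statement (N3) follows from the surjectivity of the maps $H^m(F,\zz/p^{r+1}(m))\to H^m(F,\zz/p^r(m))$. For (N4), a transfer argument reduces to the case where all finite extensions of $F$ have $p$-power degree, which is \cite[Proposition 5.2]{Voe03}.

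We recall the construction of divided powers; see \cite{Kah00,Via09}. Let $\overline K_*F$ be the quotient of $K_*F$ by the ideal generated by $\{-1\}$. The even part of this ring is commutative, and $\{a,a\}=0$ in $\overline K_2F$ for all $a\in \mg F$. Hence the map $(a,b)\mapsto 1+\{a,b\}T$, with values in the power series over the even part, is bimultiplicative. It respects the Steinberg relation, so it defines a homomorphism $x\mapsto\sum_n\gamma_n(x)T^n$ on $K_2F$. The maps $\gamma_n:K_2F\to\overline K_{2n}F$ commute with field extensions and satisfy
\begin{equation}\label{E:gamma}
\gamma_n(s_1+\dots+s_l)=\sum_{i_1<\dots<i_n}s_{i_1}\cdots s_{i_n}\qquad\text{and}\qquad \gamma_n(rx)=r^n\gamma_n(x)
\end{equation}
for symbols $s_1,\dots,s_l$, for $x\in K_2F$ and for $r\in\zz$. In particular, they induce maps $\gamma_n:k_2F\to k_{2n}F$.

\section{Detecting division algebras via symbols}

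As in \cite{Bec23}, we consider separately the behaviour of symbols after adjoining a root of unity and the symbols with a special first slot. In the first step, the trace form is replaced by the pairing of an unramified class with zero-cycles.

\begin{prop}\label{P:roots}
Suppose that $\zeta\in F^{\times p}$. Let $n\geq 1$ and $a_1,b_1,\dots,a_n,b_n\in\mg F$. If $\{a_1,b_1,\dots,a_n,b_n\}\neq 0$ in $k_{2n}F$, then $A=\bigotimes_{i=1}^n(a_i,b_i)_q$ is a division algebra.
\end{prop}
\begin{proof}
Set $x=\sum_{i=1}^n\{a_i,b_i\}\in K_2F$. If $L/F$ is a field extension splitting $A$, then $x_L=qy$ for some $y\in K_2L$, by (N1). By (N2), the class $\xi_L\in k_2L$ of $y$ does not depend on the choice of $y$. Set
$$\Xi_L=\gamma_n(\xi_L)\in k_{2n}L\,.$$
These classes are compatible with extensions of $L$. Let $X$ be the Severi--Brauer variety of $A$. Define a homomorphism $\phi$ from the group of zero-cycles on $X$ to $k_{2n}F$ by sending a closed point $z$ to $\N_{F(z)/F}(\Xi_{F(z)})$. For any finite extension $L/F(z)$ we have
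\begin{equation}\label{E:phi}
\N_{L/F}(\Xi_L)=[L:F(z)]\cdot\phi(z)\,.
\end{equation}

We claim that $\phi$ factors through $\CH_0(X)$. Let $C$ be the normalisation of a closed integral curve in $X$, let $f\in\mg{F(C)}$, and let $v$ be a closed point of $C$. The fields $F(C)$ and $F(v)$ split $A$. Write $x_{F(C)}=qy$. The residue $\partial_v(y)$ is a $q$th root of unity, hence a $p$th power. Therefore $\xi_{F(C)}=\sum_j\{u_j,u_j'\}$ for some units $u_j,u_j'$ at $v$. Applying a specialisation homomorphism at $v$ to the equation $x_{F(C)}=qy$, we find that $\xi_{F(v)}=\sum_j\{\overline u_j,\overline u_j'\}$. By \eqref{E:gamma}, it follows that
$$\partial_v(\{f\}\cdot\Xi_{F(C)})=v(f)\cdot\Xi_{F(v)}\,.$$
The reciprocity law for proper curves \cite[Proposition 2.2]{Ros96} now gives
$$\sum_v v(f)\cdot\N_{F(v)/F}(\Xi_{F(v)})=0\,.$$
By \eqref{E:phi}, the left side is the value of $\phi$ on the push-forward to $X$ of the divisor of $f$. This proves the claim.

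Since the given symbol is nonzero, $a_1,\dots,a_n$ are independent in $\mg F/F^{\times p}$. Hence the field $E=F(\alpha_1,\dots,\alpha_n)$ with $\alpha_i^q=a_i$ has degree $q^n$ over $F$. It splits $A$, and $\xi_E=\sum_i\{\alpha_i,b_i\}$. As $-1\in F^{\times p}$, the projection formula yields
$$\N_{E/F}(\Xi_E)=\N_{E/F}(\{\alpha_1,b_1,\dots,\alpha_n,b_n\})=\{a_1,b_1,\dots,a_n,b_n\}\neq 0\,.$$
By \eqref{E:phi}, there is thus a zero-cycle $Z$ of degree $q^n$ on $X$ with $\phi(Z)\neq 0$.

The degree map identifies $\CH_0(X)$ with $\ind(A)\zz$, by a theorem of Panin; see \cite{CM06}. If $\ind(A)<q^n$, then the class of $Z$ lies in $p\,\CH_0(X)$, which forces $\phi(Z)=0$. Therefore $\ind(A)=q^n$.
\end{proof}

The second step starts from a norm equation of the kind used in Albert's criterion for division algebras.

\begin{prop}\label{P:zeta}
Suppose that $\zeta\notin F^{\times p}$. Let $n\geq 1$ and $b,a_2,b_2,\dots,a_n,b_n\in\mg F$. If $\{\zeta,b,a_2,b_2,\dots,a_n,b_n\}\neq 0$ in $k_{2n}F$, then $A=(\zeta,b)_q\otimes\bigotimes_{i=2}^n(a_i,b_i)_q$ is a division algebra.
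\end{prop}
\begin{proof}
Set $A'=\bigotimes_{i=2}^n(a_i,b_i)_q$, $s=\{a_2,b_2,\dots,a_n,b_n\}\in K_{2n-2}F$ and $r=q^n/p$. Since $q>2$ and $\zeta\notin F^{\times p}$, the extension $F(\mu_{p^\infty})/F$ has Galois group $\zz_p$. Its subextensions of degrees $p$ and $q$ are $F(\sqrt[p]\zeta)$ and $L=F(\sqrt[q]\zeta)$. The algebra $(\zeta,b)_q$ is generated by $L$ and an element $y$ with $y^q=b$ which induces a generator $\sigma$ of the Galois group of $L/F$.

Suppose that $A$ is not a division algebra. Then there is a left $A$-module $M$ of dimension $q^{2n}/p$ over $F$. The simple subalgebra $L\otimes A'$ of $A$ has dimension $q^{2n-1}$, so $M$ is free of rank $q/p$ over it. We may thus write $M=L\otimes M_0$ with $M_0=(A')^{q/p}$. The algebra $B=\End_{A'}(M_0)$ has degree $r$ and the same splitting fields as $A'$. The element $y$ acts on $M$ as $g\circ(\sigma\otimes 1)$ for some $g\in\mg{(L\otimes B)}$, whence $b=g\cdot\sigma(g)\cdots\sigma^{q-1}(g)$. For $u=\Nrd(g)\in\mg L$ we obtain
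$$b^r=\N_{L/F}(u)\,.$$

Let $\psi\in H^1(F,\qq_p/\zz_p)$ be a character of order $q^n$ of the Galois group of $F(\mu_{p^\infty})/F$. For every extension $L'/F$, the cup product with $\psi$ gives homomorphisms $K_mL'\to H^{m+1}(L',\qq_p/\zz_p(m))$. They factor through $\overline K_mL'$, because $\psi$ is divisible by $2$ in $H^1(F,\qq_p/\zz_p)$.

Let $L'/L$ be a finite extension splitting $A'$. Then $s_{L'}\in q^{n-1}\overline K_{2n-2}L'$, by (N1) and \eqref{E:gamma}. As $\psi_L$ has order $q^{n-1}$, we get $(\psi\cup s)_{L'}=0$. The reduced norm $u$ is a product of norms from such extensions $L'/L$. Hence $(\psi\cup s)_L\cup\{u\}=0$, by the projection formula. Taking the corestriction to $F$ gives
$$r\psi\cup s\cup\{b\}=0\quad\text{in }H^{2n}(F,\qq_p/\zz_p(2n-1))\,.$$
The character $r\psi$ has order $p$ and defines the extension $F(\sqrt[p]\zeta)/F$. By (N3) and the norm residue theorem, we conclude that $\{\zeta,b\}\cdot s=0$ in $k_{2n}F$, contrary to the hypothesis.
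\end{proof}

\begin{thm}\label{T1}
Suppose that $q>2$ and that $F$ contains a primitive $q$th root of unity. Let $n\geq 1$ be such that $H_p^{2n}(F)\neq 0$. Then some tensor product of $n$ symbol algebras of degree $q$ over $F$ is a division algebra. In particular, if $p$ is odd, then $\lambda'_p(F)\geq n$.
\end{thm}
\begin{proof}
We have $k_{2n}F\neq 0$. Set $F'=F(\sqrt[p]\zeta)$. If some symbol in $k_{2n}F$ stays nonzero over $F'$, then by Proposition~\ref{P:roots} the associated tensor product is a division algebra over $F'$, and hence over $F$. Otherwise $\zeta\notin F^{\times p}$, and $k_{2n}F=\{\zeta\}\cdot k_{2n-1}F$ by (N4). Then $k_{2n}F$ contains a nonzero symbol with first slot $\zeta$, and Proposition~\ref{P:zeta} applies. For the last statement, take $q=p$.
\end{proof}

\section{Semilinear actions and the cyclotomic trace}

From now on, all fields have characteristic $p$. For $a\in F$ and $b\in\mg F$, let $[a,b)$ denote the $F$-algebra generated by $x,y$ with $y^p-y=a$, $x^p=b$ and $xyx^{-1}=y+1$. We use the same notation for its class $a\dlog b$ in $H^2_p(F)=\Br_p(F)$.

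Kato--Milne cohomology has no divided powers to play the role of those in the previous section. We realise it instead as the homotopy of a spectrum on which algebraic $K$-theory acts.

For a commutative $\ff_p$-algebra $R$, let $\bK(R)$ be its connective $K$-theory spectrum and $\TC(R)$ its $p$-typical topological cyclic homology. Let $\bQ(R)$ be the cofibre of the cyclotomic trace modulo $p$,
$$\bK(R)/p\longrightarrow\TC(R)/p\,.$$
The cyclotomic trace is a lax symmetric monoidal transformation of functors on small stable $\infty$-categories \cite{BGT14}. Hence $\bQ(R)$ is a $\bK(R)$-module, functorially in $R$. For a finite \'etale $R$-algebra $S$, restriction of scalars induces a $\bK(R)$-linear transfer $\tr:\bQ(S)\to\bQ(R)$. It commutes with base change, and it is equivariant for the group of $R$-automorphisms of $S$, which acts trivially on $\bQ(R)$.

For a field $F$ we have the following facts.
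\begin{enumerate}
\item[(Q1)] There are natural isomorphisms $\pi_j\bQ(F)\simeq H_p^{j+2}(F)$ for $j\geq -1$, and $\pi_j\bQ(F)=0$ for $j<-1$.
\item[(Q2)] For $t\in\mg F$, multiplication by $\{t\}\in\pi_1\bK(F)$ corresponds, up to sign, to the exterior product with $\dlog t$.
\item[(Q3)] For a finite Galois extension $E/F$, the map $\tr:\pi_0\bQ(E)\to\pi_0\bQ(F)$ is the corestriction $\Br_p(E)\to\Br_p(F)$.
\end{enumerate}

Statement (Q1) combines theorems of Geisser--Levine \cite{GL00}, Hesselholt \cite{Hes96} and Geisser--Hesselholt \cite{GH99}; see \cite[Section 4.4]{CMM21}, where the fibre is used in place of the cofibre. We recall how the isomorphism arises, in order to deduce (Q2) and (Q3). The spectrum $\TC(F)$ is the fibre of $1-\mathrm{Frob}$ on $\TR(F)$, and $\pi_*\TR(F)$ is the de Rham--Witt complex $W\Omega_F^*$. The boundary map gives a surjection $W\Omega_F^{j+1}\to\pi_j\bQ(F)$, which (Q1) identifies with the projection $W\Omega_F^{j+1}\to\Omega_F^{j+1}\to H_p^{j+2}(F)$.

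The boundary map is $\bK(F)$-linear and commutes with transfers. The image of $\{t\}$ in $W\Omega^1_F$ is $\dlog[t]$, by \cite[Lemma 4.2.3]{GH99}, and this gives (Q2). The transfer $W\Omega_E^1\to W\Omega_F^1$ followed by scalar extension to $E$ is the sum of the Galois conjugates. Since $\Omega^1_F\to\Omega^1_E$ is injective, the transfer therefore induces the usual trace $\Omega_E^1\to\Omega_F^1$. The latter induces the corestriction on $\Br_p$, which gives (Q3).

\smallskip
Fix $n\geq 1$ and set $\Gamma=\zz^n$. For a spectrum $Y$ with an action of $\Gamma$, let $Y^{h\Gamma}$ be the spectrum of homotopy fixed points. For $u\in\pi_0(Y^{h\Gamma})$ we write $\overline u$ for its image in $\pi_0Y$. The classifying space of $\Gamma$ is the torus $(S^1)^n$. As this is a finite complex, $Y\mapsto Y^{h\Gamma}$ commutes with filtered colimits. The $n$ projections to $S^1$ define stable cohomotopy classes $e_1,\dots,e_n$ of the torus, which anticommute and have square zero. The torus splits stably into a wedge of spheres. So, if $\Gamma$ acts trivially on $Y$, then
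\begin{equation}\label{E:torus}
\pi_0(Y^{h\Gamma})=\bigoplus_{j=0}^n\ \bigoplus_{i_1<\dots<i_j}e_{i_1}\cdots e_{i_j}\cdot\pi_jY\,,
\end{equation}
where each summand is a copy of $\pi_jY$, and the component of $u$ for $j=0$ is $\overline u$.

Suppose that $\Gamma$ acts on a commutative $\ff_p$-algebra $R$. A finitely generated projective $R$-module $M$ with a semilinear action of $\Gamma$ is a homotopy fixed point of the groupoid of such modules. It therefore has a class
$$[M]\in\pi_0(\bK(R)^{h\Gamma})\,.$$
These classes are compatible with direct sums, tensor products and equivariant scalar extension. If $n=1$ and $\Gamma$ acts trivially on $R=F$, then $M$ is a vector space with an automorphism $g$, and $[M]=\dim M\pm e_1\{\det g\}$ in terms of \eqref{E:torus}.

\section{Constructing division algebras in characteristic $p$}

Set $G=\Gamma/q\Gamma=(\zz/q)^n$, with standard generators $\sigma_1,\dots,\sigma_n$. Let $E$ be a $G$-Galois $F$-algebra, not necessarily a field, and let $t_1,\dots,t_n\in\mg F$. We denote by $(E;t_1,\dots,t_n)$ the $F$-algebra generated by $E$ and commuting elements $x_1,\dots,x_n$ subject to $x_i^q=t_i$ and $x_ic=\sigma_i(c)x_i$ for $c\in E$. It is a tensor product of $n$ cyclic algebras of degree $q$.

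We say that $E$ \emph{carries} a class $\rho\in\Br_p(F)$ if there exists $u\in\pi_0(\bQ(E)^{h\Gamma})$ with $pu=0$ and $\tr(\overline u)=\rho$. This property is preserved under extension of the base field.

\begin{prop}\label{P:carry}
Suppose that $E$ carries $\rho$ and that $\rho\wedge\dlog t_1\wedge\dots\wedge\dlog t_n\neq 0$ in $H_p^{n+2}(F)$. Then $A=(E;t_1,\dots,t_n)$ is a division algebra.
\end{prop}
\begin{proof}
Choose $u$ as in the definition. Every finitely generated left $A$-module is a finitely generated projective $E$-module on which $\Gamma$ acts semilinearly through $x_1,\dots,x_n$. Suppose that $A$ is not a division algebra. Then $A\simeq M^{\oplus p}$ for some left $A$-module $M$, and hence
$$[A]\cdot u=[M]\cdot pu=0\quad\text{in }\pi_0(\bQ(E)^{h\Gamma})\,.$$

Let $P=F[x_1,\dots,x_n]\subseteq A$, viewed as an $F$-linear representation of $\Gamma$. Then $A=E\otimes_FP$ with the diagonal action, so $[A]$ is the image of $[P]\in\pi_0(\bK(F)^{h\Gamma})$. The transfer sends $u$ to an element $w\in\pi_0(\bQ(F)^{h\Gamma})$ satisfying
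$$[P]\cdot w=0\,,\qquad pw=0\qquad\text{and}\qquad\overline w=\rho\,.$$

Now $P=\bigotimes_iF[x_i]$, and $x_i$ acts on $F[x_i]$ with determinant $(-1)^{q-1}t_i=t_i$. Thus $[P]=\prod_{i=1}^n(q\pm e_i\{t_i\})$. Using first that $qw=0$ and then that $e_i^2=0$, we obtain
$$0=[P]\cdot w=\pm\, e_1\cdots e_n\{t_1\}\cdots\{t_n\}\cdot w=\pm\, e_1\cdots e_n\{t_1\}\cdots\{t_n\}\cdot\rho\,.$$
By \eqref{E:torus}, this means that $\{t_1\}\cdots\{t_n\}\cdot\rho=0$ in $\pi_n\bQ(F)$. In view of (Q2), this contradicts the hypothesis.
\end{proof}

It remains to find Galois algebras carrying a given class. We do so first over fields with $[F:F^p]=p$. The next lemma is related to Saltman's work on splitting fields of cyclic $p$-algebras \cite{Sal77}. The change of the second slot in its proof is the device used by Chapman, Florence and McKinnie \cite[Theorem 4.7]{CFM20} to find common cyclic splitting fields.

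\begin{lem}\label{L:split}
Suppose that $[F:F^p]=p$. Let $L/F$ be a finite separable extension.
\begin{enumerate}
\item[$(a)$] There exists $y\in\mg L$ such that $\Br_p(L)=\{[a,y)\mid a\in F\}$.
\item[$(b)$] For every $\beta\in\Br(L)$ with $q\beta=0$, there is a cyclic extension $Z/F$ of degree dividing $q$ such that $LZ$ splits $\beta$.
\end{enumerate}
\end{lem}
\begin{proof}
$(a)$ Write $L=F(z)$ and $m=[L:F]$. Choose $b\in F\smallsetminus F^p$ and a power $\ell$ of $p$ with $\ell>m$. Set $y=b-z^\ell$. Then $dy=db$ is a basis of $\Omega^1_L$. Hence every element of $\Br_p(L)$ has the form $[c,y)=[c^\ell,y)$ with $c\in L$. Write $c=\sum_{i=0}^{m-1}c_iz^i$ with $c_i\in F$, and set $a=\sum_{i=0}^{m-1}c_i^\ell b^i\in F$. Then
$$(a-c^\ell)\dlog y=\sum_{i=1}^{m-1}c_i^\ell\,\frac{b^i-z^{\ell i}}{b-z^\ell}\,db=\sum_{j=1}^{m-1}f_j^\ell\, b^j\dlog b\,,$$
where $f_j=\sum_{i\geq j}c_iz^{i-j}$. For $1\leq j<m$, write $j=hj'$ with $h$ a power of $p$ and $p\nmid j'$. Then $p$ divides $\ell/h$, so the form $f_j^{\ell/h}b^{j'}\dlog b$ is exact. Therefore $[f_j^\ell b^j,b)=[f_j^{\ell/h}b^{j'},b)=0$. We conclude that $[a,y)=[c,y)$.

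$(b)$ For $\chi\in H^1(F,\qq_p/\zz_p)$, let $F_\chi/F$ be the associated cyclic extension. We argue by induction on $q$, starting from the trivial case $q=1$. By the induction hypothesis, there is a character $\chi'$ killed by $q/p$ such that $L'=LF_{\chi'}$ splits $p\beta$. Since $\cd_p(F)\leq 1$, we have $\chi'=p\chi''$ for some character $\chi''$. Choose $y$ as in $(a)$ for $L'/F$. The class $\beta_{L'}-\chi''_{L'}\cup(y)$ is killed by $p$, so it equals $\psi_{L'}\cup(y)$ for some $\psi\in H^1(F,\qq_p/\zz_p)$ with $p\psi=0$. Set $\chi=\chi''+\psi$. Then $p\chi=\chi'$ and $\beta_{L'}=\chi_{L'}\cup(y)$. Hence $Z=F_\chi$ contains $F_{\chi'}$ and has the required properties.
\end{proof}

\begin{prop}\label{P:rankone}
Suppose that $[F:F^p]=p$. Then every nonzero $\rho\in\Br_p(F)$ is carried by a $G$-Galois field extension $E/F$.
\end{prop}
\begin{proof}
By Witt's theorem, $\Br(F)$ is $p$-divisible. Choose $\beta\in\Br(F)$ with $q^n\beta=\rho$. Then $p\beta$ has order $q^n$. By Lemma~\ref{L:split}, we can choose successively cyclic extensions $Z_1,\dots,Z_n$ of $F$ of degree dividing $q$ such that $Z_1\cdots Z_j$ splits $q^{n-j}p\beta$ for $1\leq j\leq n$. The field $E=Z_1\cdots Z_n$ splits $p\beta$. Hence $[E:F]=q^n$, and the Galois group of $E/F$ can be identified with $G$.

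The class $\beta_E$ lies in $\Br_p(E)^\Gamma$, and its corestriction to $F$ is $q^n\beta=\rho$. As $\Omega_E^2=0$, it follows from (Q1) that $\pi_j\bQ(E)=0$ for all $j\geq 1$. Thus the connective cover $Y$ of $\bQ(E)$ is the Eilenberg--MacLane spectrum of the $\Gamma$-module $\Br_p(E)$, and $\pi_0(Y^{h\Gamma})=\Br_p(E)^\Gamma$. Let $u$ be the image of $\beta_E$ under $\pi_0(Y^{h\Gamma})\to\pi_0(\bQ(E)^{h\Gamma})$. Then $pu=0$ and $\overline u=\beta_E$, so $\tr(\overline u)=\rho$ by (Q3).
\end{proof}

As in \cite[Theorem 4.3]{CD17}, we now use two slots of a symbol to produce the cyclic extensions and keep the remaining slots as the elements $t_i$.

\begin{thm}\label{T2}
Let $F$ be a field of characteristic $p$, and let $n\geq 1$ be such that $H_p^{n+2}(F)\neq 0$. Then some tensor product of $n$ cyclic algebras of degree $q$ over $F$ is a division algebra. In particular, $\lambda'_p(F)\geq n$.
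\end{thm}
\begin{proof}
Choose $a\in F$ and $b,t_1,\dots,t_n\in\mg F$ with
$$a\dlog b\wedge\dlog t_1\wedge\dots\wedge\dlog t_n\neq 0\quad\text{in }H_p^{n+2}(F)\,.$$
Since $db\wedge dt_1\neq 0$, the elements $b$ and $t_1$ are algebraically independent over $\ff_p$. Interchanging them if necessary, we may assume that $b$ is transcendental over $k=\ff_p(a)$. By Proposition~\ref{P:carry}, it suffices to find a $G$-Galois $F$-algebra carrying $[a,b)$.

For $r\in\nat$, consider the rational function field $F_r=k^{1/p^r}(X)$. Let $\iota_r:F_r\to F$ be the embedding given by $X\mapsto b$ and by $c\mapsto c^{p^r}$ for $c\in k^{1/p^r}$. It sends the class $[a,X)$ to $[a^{p^r},b)=[a,b)\neq 0$. In particular, $[a,X)$ stays nonzero over $F_\infty=\bigcup_rF_r$.

We have $[F_\infty:F_\infty^p]=p$. Proposition~\ref{P:rankone} provides a $G$-Galois field extension $E_\infty/F_\infty$ and an element $u\in\pi_0(\bQ(E_\infty)^{h\Gamma})$ with $pu=0$ and $\tr(\overline u)=[a,X)$. For large $r$, the extension descends to compatible $G$-Galois extensions $E_r/F_r$ with union $E_\infty$. By (Q1), the functor $\bQ$ commutes with directed unions of fields, so
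$$\pi_0(\bQ(E_\infty)^{h\Gamma})=\varinjlim_r\pi_0(\bQ(E_r)^{h\Gamma})\qquad\text{and}\qquad \pi_0\bQ(F_\infty)=\varinjlim_r\pi_0\bQ(F_r)\,.$$
Hence $u$ and the two equations descend to some finite level $r$. In other words, $E_r$ carries $[a,X)\in\Br_p(F_r)$. The base change of $E_r$ along $\iota_r$ then carries $[a,b)$.

For the last statement, take $q=p$.
\end{proof}

\section{Iterated power series over a finite field}

We finally verify that Theorem~\ref{B} is optimal. The value of $\lambda_p'$ below is known from work of Aravire and Jacob \cite{AJ95} for $p=m=2$, and from Chipchakov's study of maximally complete fields \cite{Chi19} in general. We give a direct proof.

\begin{prop}\label{P:example}
Let $m\geq 2$ and $F=\ff_p(\!(t_1)\!)\ldots(\!(t_m)\!)$. Then $H_p^{m+1}(F)\neq 0$ and $\lambda'_p(F)=m-1$.
\end{prop}
\begin{proof}
The elements $t_1,\dots,t_m$ form a $p$-basis of $F$. Sending $f\dlog t_1\wedge\dots\wedge\dlog t_m$ to the constant coefficient of $f$ defines a surjection $H_p^{m+1}(F)\to\ff_p$. Hence $\lambda'_p(F)\geq m-1$, by Theorem~\ref{T2}.

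Every element of $\Br_p(F)$ is the class of an algebra $D=\bigotimes_{i=1}^m[a_i,t_i)$. We suppose that $D$ is a division algebra and derive a contradiction. The standard henselian valuation $v:\mg F\to\zz^m$ extends to $D$, and the residue ring $\overline D$ is a finite field.

Let $x_i,y_i$ be the standard generators of $[a_i,t_i)$. Then $P=F(x_1,\dots,x_m)$ is a maximal subfield of $D$. It is spherically complete, with value group $\frac1p\zz^m$ and residue field $\ff_p$. On $P$, the map $w\mapsto wy_i-y_iw$ is the derivation $\partial_i=x_i\,\partial/\partial x_i$. For $w\in\mg P$ we have $v(\partial_iw)\geq v(w)$, with equality if the $i$th coordinate of $v(w)$ is not an integer.

By spherical completeness, $y_i+P$ contains an element $z_i$ of maximal value. We have
\begin{equation}\label{E:conj}
x_jz_ix_j^{-1}=z_i+\delta_{ij}\,,
\end{equation}
so $v(z_i)\leq 0$. The commutators $z_iz_j-z_jz_i$ lie in $P$. As $\partial_i^p=\partial_i$, the element $w_i=z_i^p-z_i$ centralises $P$. Hence $w_i\in P$, and $\partial_iw_i=0$.

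Choose $i$ with $v(z_i)$ minimal, and suppose that $v(z_i)<0$. We first show that $v(z_i)\notin v(\mg P)$. Assume that $v(c)=v(z_i)$ with $c\in\mg P$. Then $v(cz_i-z_ic)\geq v(c)>v(cz_i)$, so $(z_ic^{-1})^p$ has the same residue as $w_ic^{-p}\in P$. Therefore the residue $\varepsilon$ of $z_ic^{-1}$ lies in $\ff_p$. This gives $v(z_i-\varepsilon c)>v(z_i)$, contrary to the choice of $z_i$.

Consequently, for some $j$, the $j$th coordinate of $v(w_i)=pv(z_i)$ is not an integer. With $c=z_iz_j-z_jz_i$ we have $\partial_jw_i=\partial_i^{p-1}c-c$, and so
$$pv(z_i)=v(\partial_jw_i)\geq v(c)\geq v(z_i)+v(z_j)\,.$$
Thus $v(z_j)\leq (p-1)v(z_i)\leq v(z_i)$, and $v(z_j)=v(z_i)$ by the choice of $i$. Then $v(w_j)=v(w_i)$, which implies $\partial_jw_j\neq 0$, a contradiction.

Hence $v(z_i)=0$ for all $i$. By \eqref{E:conj}, conjugation by $x_1,\dots,x_m$ now defines a faithful action of $(\zz/p)^m$ on $\overline D$. This is impossible, because $m\geq 2$ and the automorphism group of a finite field is cyclic.
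\end{proof}

\end{document}
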